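\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newenvironment{proof}{\noindent{\bf Proof.} }{\hfill$\Box$\medskip}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\wH}{\widetilde{H}}

\begin{document}

\title{\bf A lower bound theorem for flag manifolds, and minimal flag
triangulations of sphere bundles over the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\hrule\medskip
\noindent{\bf Abstract}\medskip

{\small Let $M$ be a flag triangulation of a closed connected manifold of
dimension $d\geq 3$, with $f_0$ vertices and $f_1$ edges, and put
$\gamma_2(M)=f_1-(2d-1)f_0+2(d^2-1)$. We prove that $(a)$
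$\gamma_2(M)\geq 2(d^2-1)\,\beta_1(M;\FF)$ for every field $\FF$, and that
$(b)$ equality occurs for every $d$ and every value of $\beta_1$. For $d=3$,
the inequality $(a)$ was conjectured by Bibby, Odesky, Wang, Wang, Zhang and
Zheng. In general it is the flag counterpart of the Novik--Swartz theorem
(Kalai's conjecture) on the first Betti number. We deduce that $(c)$ if
$H_1(M;\ZZ)\neq 0$ then $M$ has at least $6d$ vertices, and that $(d)$ exactly
one such $M$ has $6d$ vertices. It triangulates $S^1\times S^{d-1}$ for even
$d$ and the twisted $S^{d-1}$-bundle over $S^1$ for odd $d$. For the other
bundle the minimum is $6d+1$ or $6d+2$; we do not decide which. The method comes
from the work of Bagchi and Datta on arbitrary triangulations of these bundles:
vertices are inserted gradually, the change in homology is read from their
links, and induced subcomplexes are controlled by Alexander duality. Here the
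homology has coefficients in a Clifford algebra which records the non-edges.}

\medskip\hrule

\section{Preliminaries}

Complexes are finite, apart from one example in Section 5. A complex is
{\em flag} if every clique of its edge graph is a face. We identify a flag
complex with its graph. A {\em non-edge} is a pair of distinct non-adjacent
vertices.

Let $G$ be a graph with vertex set $V$, and let $X\subseteq V$. We write $G[X]$
and $G-X$ for the subgraphs induced on $X$ and on $V\setminus X$. The set
$N(X)$ consists of the vertices outside $X$ which have a neighbour in $X$, and
$N[X]=X\cup N(X)$. Thus $\lk v=G[N(v)]$ and $\st v=G[N[v]]$. We call $X$
{\em connected} if $G[X]$ is non-empty and connected. The graph $G/X$ is
obtained by replacing $X$ with a single vertex adjacent to $N(X)$. Joins are
denoted by $\ast$, and $O_j$ is the join of $j$ copies of the two-point
sphere $S^0$.

A {\em homology $(e-1)$-sphere} is a complex in which the link of each face
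$\sigma$, including $\sigma=\emptyset$, has the integral homology of
$S^{e-1-\#\sigma}$. A {\em homology $d$-manifold} is a connected complex whose
vertex links are homology $(d-1)$-spheres. Every triangulation of a closed
connected manifold is one. A homology sphere is not a cone, so each vertex of a
flag homology sphere has a non-neighbour.

The next lemma is Lefschetz duality \cite[\S\S70--71]{mu}, written for induced
subcomplexes as in \cite[Lemma 4.1]{bd}. Coefficients are in a field.

\begin{lemma}[Alexander duality]\label{dual}
$(a)$ If $L$ is a homology $(e-1)$-sphere and $W$ is a set of its vertices, then
$\wH_i(L[W])\cong\wH_{e-2-i}(L-W)$. $(b)$ If $M$ is a homology $d$-manifold,
orientable over the coefficient field, then $H_i(M[W])\cong H_{d-i}(M,M-W)$.
\end{lemma}

The following fact is well known.

\begin{lemma}\label{match}
A flag complex $G$ with $\wH_{j-1}(G)\neq0$ has $j$ disjoint non-edges. If no
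proper induced subcomplex has non-zero $\wH_{j-1}$, then every vertex $v$ has a
non-neighbour and $\wH_{j-2}(\lk v)\neq0$.
\end{lemma}

\begin{proof}
In the minimal case $G$ is not a cone, and the Mayer--Vietoris sequence embeds
$\wH_{j-1}(G)$ in $\wH_{j-2}(\lk v)$. By induction on $j$, the link has $j-1$
disjoint non-edges. Add to these a non-edge at $v$.
\end{proof}

Our third lemma is related to the connectivity theorem of Athanasiadis \cite{at}.

\begin{lemma}\label{sep}
Let $L$ be a flag homology $(e-1)$-sphere, $e\geq3$. Suppose that $L-S$ has two
distinct components, each of which contains a neighbour of every vertex of $S$.
\begin{enumerate}
\item[$(a)$] $\wH_{e-2}(L[S])\neq0$, so $S$ contains $e-1$ disjoint non-edges.
\item[$(b)$] If $S=S'\sqcup T\sqcup S''$, where $S'$ and $S''$ are non-empty and
no edge joins them, then $T$ contains $e-2$ disjoint non-edges.
\end{enumerate}
\end{lemma}

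\begin{proof}
Part $(a)$ follows from Lemmas \ref{dual} and \ref{match}. For $(b)$, the complex
$L-T$ is the union of $L-(T\cup S')$ and $L-(T\cup S'')$, which intersect in
$L-S$. The difference of the two given components is a non-zero class in
$\wH_0(L-S)$, and it vanishes in both pieces. Hence $H_1(L-T)\neq0$. By duality
$\wH_{e-3}(L[T])\neq0$, and Lemma \ref{match} applies.
\end{proof}

\section{Clifford algebras of graphs}

Fix a field $\FF$ and a real number $0<q<1$. Put
\[
t=\frac{q}{1+q},\qquad \rho=\frac{1-q}{1+q}=1-2t .
\]
For a finite-dimensional vector space $A$, let $\Gamma A\subseteq A\otimes A$ be
the space of symmetric tensors. Write $a^{[2]}=a\otimes a$ and
$a\cdot b=a\otimes b+b\otimes a$. Given a subspace $E\subseteq\Gamma A$, put
$Z=\Gamma A/E$. Let $U=U(A,E)$ be the Clifford algebra generated by $A$ over the
polynomial ring ${\rm Sym}\,Z$, with $a^2$ equal to the class of $a^{[2]}$ in
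$Z$. We grade it by placing $A$ in degree 1 and $Z$ in degree 2.

Like any Clifford algebra of a free module, $U$ is free over ${\rm Sym}\,Z$ on
the ordered square-free monomials in a basis of $A$. So its Hilbert series is
\[
h_U=(1+q)^{\dim A}\,(1-q^2)^{-\dim Z}.
\]
The {\em size} of a finitely generated graded right $U$-module $Q$ is
$\|Q\|=h_Q/h_U$. It is non-negative and additive on exact sequences. For a
subspace $P\subseteq A$, the monomial basis shows that $U$ is a free left module
over $U_P=U(P,E\cap\Gamma P)$. Hence extension of scalars from $U_P$ to $U$ is
exact and preserves size.

For a subspace $A_0\subseteq A$, let $Q(A,E,A_0)$ be the cokernel of
\[
E\otimes U\to(A/A_0)\otimes U,\qquad
\Big(\sum a\otimes b\Big)\otimes x\mapsto\sum\bar a\otimes bx ,
\]
with $A/A_0$ in degree 1. We denote its size by $\kappa(A,E,A_0)$.

\begin{lemma}\label{alg}
\begin{enumerate}
\item[$(a)$] For every subspace $P\subseteq A$,
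\[
\kappa(A,E,A_0)\leq\kappa(A,E,A_0+P)+\kappa(P,E\cap\Gamma P,A_0\cap P).
\]
\item[$(b)$] If $A_0$ is the kernel of a non-zero functional $\lambda$, and $P$
is a subspace of $(\lambda\otimes1)E$, then $\kappa(A,E,A_0)\leq q/h_{U_P}$.
\item[$(c)$] Let $g$ be an automorphism of $A$ over $\FF(\epsilon)$ which
preserves $A_0$, and let $E^0$ be the limit of $gE$ in the Grassmannian at
$\epsilon=0$. Then $\kappa(A,E,A_0)\leq\kappa(A,E^0,A_0)$.
\item[$(d)$] Let $\phi\colon A\to A'$ be a linear surjection which carries $E$
into $E'\subseteq\Gamma A'$, and put $U'=U(A',E')$. Then $\|Q\|\leq\|Q\otimes_UU'\|$
for every $Q$, the second size being taken over $U'$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(a)$ The submodule generated by $P$ is a quotient of
$Q(P,E\cap\Gamma P,A_0\cap P)\otimes_{U_P}U$. Factoring it out leaves
$Q(A,E,A_0+P)$.

$(b)$ The module is a quotient of $U/PU=\FF\otimes_{U_P}U$, shifted by one degree.

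$(c)$ The spaces $gE$ and $E^0$ are the two fibres of a direct summand of
$\Gamma A$ over the local ring $\FF[\epsilon]_{(\epsilon)}$. Carry out the
construction over this ring. The algebra is free in each degree, so both fibres
have the same $h_U$. In each degree, the dimension of the cokernel on the special
fibre is at least that on the generic fibre.

$(d)$ We get $U'$ from $U$ by first factoring out a basis of the kernel of
$Z\to Z'$, and then a basis of $\ker\phi$. An element $z$ of the first kind is
central, and $h_Q\leq h_{Q/Qz}/(1-q^2)$. An element $y$ of the second kind then
has square zero and anticommutes with $A$, so $h_Q\leq(1+q)h_{Q/Qy}$. The series
$h_U$ changes by exactly these factors.
\end{proof}

Now let $G$ be a graph, and regard its vertex set $V$ as a basis of $\FF^V$. Let
$E(G)\subseteq\Gamma\FF^V$ be spanned by the tensors $v^{[2]}$, $v\in V$, and
$v\cdot v'$, $vv'$ an edge. The non-edges form a basis of the quotient.

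For $\emptyset\neq X\subseteq V$, let $\lambda_X$ be the sum of the coordinates in
$X$. Put $A_X=\ker\lambda_X$ and $E_X=E(G)\cap\Gamma A_X$. Thus $E_X$ is the kernel
of the surjection $\lambda_X\otimes1\colon E(G)\to\FF^{N[X]}$, and
\begin{equation}\label{dimE}
\dim E_X=\dim E(G)-\#N[X].
\end{equation}
The space $E_X$ is spanned by $E(G-X)$, the tensors $(x-x')^{[2]}$ for edges $xx'$
of $G[X]$, and the tensors $s\cdot(x-x')$ with $s\notin X$ and
$x,x'\in X\cap N(s)$. Define
\[
\delta(G,X)=\kappa(A_X,E_X,\FF^{V\setminus X}).
\]
This is zero if $\#X=1$. By Lemma \ref{alg}$(a)$,
\begin{equation}\label{restr}
\delta(G,X)\leq\delta(G[W],X)\quad\mbox{for } W\supseteq X.
\end{equation}
Equality holds if $W\supseteq N[X]$, because $E(G-X)$ contributes no relations to
the module.

The next four lemmas bound $\delta$ under operations on graphs. They are modelled
on vertex splitting and coning in rigidity theory (cf. \cite{wh}).

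\begin{lemma}[Deletion]\label{del}
Let $c\in X$ and $\#X\geq2$. If $N(c)\cap N[X\setminus c]$ contains $k$ disjoint
non-edges and one further vertex, then
$\delta(G,X)\leq\delta(G-c,X\setminus c)+t\rho^k$.
\end{lemma}

\begin{proof}
Let $\lambda$ be the $c$-coordinate on $A_X$. By Lemma \ref{alg}$(a)$, it is enough
to show that $\kappa(A_X,E_X,\ker\lambda)\leq t\rho^k$. To each of the $2k+1$ given
vertices $s$ associate the vector $s-c$ if $s\in X$, and the vector $s$ otherwise.
These vectors are independent. They lie in $(\lambda\otimes1)E_X$, as one sees from
$(c-s)^{[2]}$ in the first case, and from $s\cdot(c-x)$ with
$x\in N(s)\cap X\setminus c$ in the second. Modulo $E(G)$, the product of the
vectors associated with $s$ and $s'$ is $s\cdot s'$. So their span $P$ satisfies
$h_{U_P}\geq(1+q)^{2k+1}(1-q^2)^{-k}$. Apply Lemma \ref{alg}$(b)$.
\end{proof}

\begin{lemma}[Contraction]\label{con}
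If $\emptyset\neq C\subseteq X$, then
$\delta(G,X)\leq\delta(G,C)+\delta(G/C,X/C)$, where $X/C$ is the image of $X$ in
$G/C$.
\end{lemma}

\begin{proof}
Fix $w\in C$, and identify it with the new vertex of $G/C$. Then $\FF^V=A'\oplus D$,
where $A'$ has basis $V(G/C)$ and $D$ is spanned by the vectors $c-w$, $c\in C$. Let
$g$ act as $1$ on $A'$ and as $\epsilon$ on $D$. Put $B=\FF^{N[C]}$. We claim that
the limit of $gE(G)$ is
\[
E^0=E_C\oplus\langle\, w^{[2]},\ w\cdot B\,\rangle .
\]
Indeed, $g$ preserves $E_C$ and $w^{[2]}$. Also $g(s\cdot c)\to s\cdot w$ for
$s\notin C$, and $\epsilon^{-1}g(c^{[2]}-w^{[2]})\to w\cdot(c-w)$. So the limit
contains the displayed space, and the dimensions agree by (\ref{dimE}). In
particular $E^0\cap\Gamma A'=E(G/C)$.

The map $g$ preserves $A_X$ and $\FF^{V\setminus X}$. The limit of $gE_X$ lies in
$E^0_X=E^0\cap\Gamma A_X$. It equals $E^0_X$ by (\ref{dimE}), since
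$(\lambda_X\otimes1)E^0$ still contains $\FF^{N[X]}$. Parts $(c)$ and $(a)$ of
Lemma \ref{alg} give
\[
\delta(G,X)\leq\kappa(A_X,E^0_X,A_X\cap A')+\delta(G/C,X/C).
\]
By Lemma \ref{alg}$(a)$ again, the first term is at most
$\kappa(P,E^0\cap\Gamma P,P\cap A')$ with $P=A_X\cap B$. Both $P$ and $A_C\cap B$
are complements of $\FF w$ in $B$. Since $E^0$ contains $w^{[2]}$ and $w\cdot B$,
and $A'$ contains $w$, projection along $w$ identifies this triple with the one
defining $\delta(G[N[C]],C)=\delta(G,C)$.
\end{proof}

\begin{lemma}[Absorption]\label{abs}
Let $c\in X$ and $z\notin X$ be adjacent, and suppose that $V=N[X\setminus c]$.
Obtain $G'$ from $G-c$ by joining $z$ to all the other neighbours of $c$. If
$N(c)\cap N(z)$ contains $k$ disjoint non-edges, then
$\delta(G,X)\leq\delta(G',X\setminus c)+t\rho^k$.
\end{lemma}

\begin{proof}
Let $g$ send $c$ to $c+\epsilon^{-1}z$ and fix the other vertices. It preserves
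$A_X$, $\FF^{V\setminus X}$ and the span of $c^{[2]},c\cdot z,z^{[2]}$. The limit of
$gE(G)$ is $E(G^*)$, where $G^*$ is obtained by replacing each edge $sc$ with $sz$
whenever $s\notin N[z]$. In both $G$ and $G^*$ we have $N[X]=V$. So, by
(\ref{dimE}), the limit of $gE_X$ is the space $E_X$ of $G^*$. Hence
$\delta(G,X)\leq\delta(G^*,X)$. In $G^*$ the vertex $c$ is adjacent to $z$ and to
the old common neighbours of $c$ and $z$, and $G^*-c=G'$. Apply Lemma \ref{del}.
\end{proof}

Let $u$ be a fixed vertex. A {\em witness} of an edge is a vertex outside $N[u]$
which is adjacent to both its ends.

\begin{lemma}\label{cone}
$(a)$ For a new vertex $o$, we have $\delta(G\ast o,X)\leq(1-t)\,\delta(G,X)$.
$(b)$ If $Y\subseteq N(u)$ is connected and every edge of $G[Y]$ has a witness,
then $\delta(G,Y)\leq\rho\,\delta(\lk u,Y)$.
\end{lemma}

\begin{proof}
$(a)$ Adding $o$ multiplies $h_U$ by $1+q$. The relations $o\cdot(x-x')$ make $o$
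annihilate all generators of the module, so its Hilbert series does not increase.

$(b)$ We may assume $\#Y\geq2$. Send all the vertices outside $N[u]$ to a single
vertex $z$. This maps $G$ onto the vertices of $\lk u\ast\{u,z\}$, where $uz$ is a
non-edge, and it sends edges to edges or vertices. Apply Lemma \ref{alg}$(d)$ to the
induced map on $A_Y$. The new algebra is the graded tensor product of the algebra
for $(\lk u,Y)$ with $\FF\langle u,z\rangle/(u^2,z^2)$, whose Hilbert series is
$1/\rho$. The image of $E_Y$ contains the corresponding space for $\lk u$. It also
contains $u\cdot(y-y')$ and $z\cdot(y-y')$ for each edge $yy'$ of $G[Y]$. These
differences generate the module, because $Y$ is connected. So $u$ and $z$
annihilate the generators, and the extended module is a quotient of the one
defining $\delta(\lk u,Y)$.
\end{proof}

\section{Flag spheres}

The following lemma is the combinatorial core of the paper.

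\begin{lemma}\label{core}
Let $L$ be a flag homology $(e-1)$-sphere, $e\geq2$. If $X$ is connected and
$N[X]\neq V(L)$, then $\delta(L,X)\leq(\#X-1)\,t\rho^{e-2}$.
\end{lemma}

\begin{proof}
Put $\theta=t\rho^{e-2}$. We use induction on $e$, and for fixed $e$ on $\#X$. For
$e=2$, delete the leaves of a spanning tree of $X$ one at a time, using Lemma
\ref{del} with $k=0$. So let $e\geq3$.

Choose an edge $uv$ with $u\in N(X)$ and $v\notin N[X]$. Put $Y=X\cap N(u)$. Let
$Y_1,Y_2,\dots$ be the components of $Y$, and let $C_1,C_2,\dots$ be those of
$X\setminus Y$. Contract each $C_i$ to a vertex $c_i$. Call the resulting graph
$G_1$, and the image of $X$ in it $X^{(1)}$. The sets $C_i$ are mutually
non-adjacent, so contracting one does not affect the value of $\delta$ for another.
Lemma \ref{con} and the induction on $\#X$ give
\begin{equation}\label{step1}
\delta(L,X)\leq\sum_i(\#C_i-1)\,\theta+\delta(G_1,X^{(1)}).
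\end{equation}

Let $H_i$ be the component of $L-N[C_i]$ containing $u$, and put
$S_i=N(H_i)\subseteq N(C_i)$. Then $S_i$ satisfies the hypothesis of Lemma
\ref{sep}, and
\[
S_i\cap X=N(C_i)\cap Y\neq\emptyset .
\]
Further, $S_i$ contains a vertex outside $N[u]$. Otherwise $L[S_i]$ would be an
induced subcomplex of the homology $(e-2)$-sphere $\lk u$ which misses $v$, contrary
to Lemma \ref{sep}$(a)$. Such a vertex of $S_i$ does not belong to $X$.

Call $c_i$ a {\em pocket} of $Y_j$ if $S_i\subseteq N_L[Y_j]$. In that case the
neighbours of $c_i$ in $Y$ all belong to $Y_j$. Let $X_j$ consist of $Y_j$ and its
pockets. The sets $X_j$ are disjoint and mutually non-adjacent in $G_1$.

\smallskip
\noindent{\sf Claim.} $\delta(G_1,X_j)\leq(\#X_j-1)\,\theta$.
\smallskip

By (\ref{restr}), we may replace $G_1$ with its subgraph induced on $N[Y_j]$. Each
edge in $Y_j$ has a witness in this subgraph. Indeed, its link in $L$ is a flag
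homology sphere containing $u$, and so contains a non-neighbour of $u$; this remains
a witness after the contractions. We now remove the pockets of $Y_j$ in rounds, at a
cost of $\theta$ each. After each round the following will hold.
\begin{enumerate}
\item[(i)] Every vertex lies in $N[Y_j]$, and the star of $u$ is unchanged.
\item[(ii)] Every edge in $Y_j$ has a witness.
\item[(iii)] For each remaining pocket $c_i$, its set of neighbours and the graph
induced on $S_i$ are unchanged.
\end{enumerate}

To start a round, choose a vertex $z\notin N[u]$ in the set $S_i$ of some remaining
pocket. Let $\cal P$ be the set of all remaining pockets $c_i$ with $z\in S_i$.
Choose an inclusion-minimal ${\cal M}\subseteq{\cal P}$ such that every vertex of
$Y_j$ with a neighbour in $\cal P$ has a neighbour in ${\cal M}\cup\{z\}$. By
minimality, each $c_i\in\cal M$ has a neighbour $y_i\in Y_j$ which is adjacent to no
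other member of ${\cal M}\cup\{z\}$. Note that $y_i\in S_i$.

First delete the members of ${\cal P}\setminus{\cal M}$. By (iii) and Lemma
\ref{sep}$(a)$, Lemma \ref{del} applies to each with $k=e-2$. Then absorb the members
of $\cal M$ into $z$, one at a time. When the turn of $c_i$ comes, $z$ is still not
adjacent to $y_i$. Let $T$ be the set of current neighbours of $z$ in $S_i$. It
separates $z$ from $y_i$ in $L[S_i]$, so by Lemma \ref{sep}$(b)$ it contains $e-2$
disjoint non-edges of $L$. These are still non-edges, since all edges added in this
round contain $z$. So Lemma \ref{abs} applies with $k=e-2$.

The new neighbours of $z$ include neither $u$ nor any pocket, and $z$ is not in the
set $S_i$ of any remaining pocket. Hence (i) and (iii) persist. An edge which had a
witness in $\cal P$ now has the witness $z$, so (ii) persists.

When no pocket is left, Lemma \ref{cone}$(b)$ bounds the remaining term by
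$\rho\,\delta(\lk_Lu,Y_j)$. The vertex $v$ of $\lk_Lu$ lies outside $N[Y_j]$. By
the induction on $e$, this term is at most $(\#Y_j-1)\theta$. The claim follows.

\smallskip

Contract each $X_j$ to a vertex $x_j$. Call the resulting graph $G_2$, and the image
of $X$ in it $X^{(2)}$. By Lemma \ref{con} and the claim,
\begin{equation}\label{step2}
\delta(G_1,X^{(1)})\leq\sum_j(\#X_j-1)\,\theta+\delta(G_2,X^{(2)}).
\end{equation}
The set $X^{(2)}$ is connected, and each of its edges joins some $x_j$ to some $c_i$
which is not a pocket. For such an edge, both $S_i\cap Y_j$ and
$S_i\setminus N_L[Y_j]$ are non-empty. By Lemma \ref{sep}$(b)$, the set
$S_i\cap N_L(Y_j)$ contains $e-2$ disjoint non-edges. This set is disjoint from $X$,
so in $G_2$ these are non-edges among the common neighbours of $x_j$ and $c_i$.
Deleting the leaves of a spanning tree of $X^{(2)}$ in turn, we get from Lemma
\ref{del} that $\delta(G_2,X^{(2)})\leq(\#X^{(2)}-1)\theta$. Add this to
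(\ref{step1}) and (\ref{step2}).
\end{proof}

For a graph $G$, put $U(G)=U(\FF^V,E(G))$, and write $y_v$ for the generator
corresponding to $v$. Then $y_v^2=0$, adjacent generators anticommute, and each
non-edge $vv'$ gives a central variable $z_{vv'}=y_vy_{v'}+y_{v'}y_v$. For a face
$\sigma$, let $y_\sigma$ be the product of its generators. The right ideal
$y_\sigma U(G)$ has size $t^{\#\sigma}$. The modules
\[
{\cal C}_i(G)=\bigoplus_{\#\sigma=i}\sigma\otimes y_\sigma U(G),\qquad i\geq0,
\]
form a subcomplex of the augmented simplicial chain complex of $G$ with coefficients
in $U(G)$. Note that ${\cal C}_i$ is indexed by the number of vertices. Let
${\cal H}_i(G)$ be its homology, and put $b_i(G)=\|{\cal H}_i(G)\|$. This complex is
an algebraic counterpart of the $\ell^2$-complex of a right-angled Coxeter group used
by Davis and Okun \cite{do}, and $q$ corresponds to the weight in \cite{ddjo}.

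If $G'$ is an induced subgraph of $G$, we may use coefficients in $U(G)$ for $G'$
without changing any sizes. Also ${\cal C}(G\ast G')={\cal C}(G)\otimes_\FF{\cal C}(G')$.
For a point and for $S^0$, the only homology is ${\cal H}_0=\FF$. Hence
\begin{equation}\label{join}
b_i(G\ast o)=(1-t)\,b_i(G),\qquad b_i(G\ast S^0)=\rho\,b_i(G).
\end{equation}

The right annihilator of $y_v$ is $y_vU(G)$. So $v\otimes x\mapsto v\otimes y_vx$
identifies $Q(\FF^V,E(G),0)$ with ${\cal C}_1/\partial{\cal C}_2$, which has size
$1+b_1(G)-b_0(G)$. The substitution $v\mapsto v-o$ identifies the triple
$(\FF^V,E(G),0)$ with the one defining $\delta(G\ast o,V\cup\{o\})$. Therefore
\begin{equation}\label{link}
b_1(G)-b_0(G)=\delta(G\ast o,V\cup\{o\})-1 .
\end{equation}

\begin{theo}\label{sphere}
Every $n$-vertex flag homology $(e-1)$-sphere $L$, $e\geq1$, satisfies
\[
b_1(L)-b_0(L)\leq(n-2e)\,t(1-t)\rho^{e-2}-\rho^{e}.
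\]
\end{theo}

\begin{proof}
For $e=1$ both sides equal $-\rho$. Let $e\geq2$, take a vertex $v$ of degree $m$,
and put $X=V\setminus N[v]$. By Lemma \ref{dual}, $X$ is connected. Every neighbour
of $v$ has a non-neighbour of $v$ in its link, so $L/X=\lk v\ast S^0$. By
(\ref{link}), Lemma \ref{con}, Lemma \ref{cone}$(a)$ and (\ref{join}),
\[
b_1(L)-b_0(L)\leq(1-t)\,\delta(L,X)+\rho\,\big(b_1(\lk v)-b_0(\lk v)\big).
\]
By Lemma \ref{core}, the first term is at most $(n-m-2)\,t(1-t)\rho^{e-2}$. By
induction, the second is at most $(m-2e+2)\,t(1-t)\rho^{e-2}-\rho^e$.
\end{proof}

\section{The lower bound theorem}

Kalai \cite{ka} conjectured, and Novik and Swartz \cite{ns} proved under an
orientability hypothesis, that a triangulated closed $d$-manifold with $d\geq3$
satisfies
\[
f_1-(d+1)f_0+\binom{d+2}{2}\geq\binom{d+2}{2}\beta_1 .
\]
Murai \cite{mur} removed that hypothesis. For flag complexes, the left side should be
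replaced with
\[
\g_2(M)=f_1-(2d-1)f_0+2(d^2-1).
\]
Gal \cite{ga} conjectured that $\gamma_2\geq0$ for flag spheres (see also
\cite{ln}). For $d=3$ this is the Charney--Davis inequality proved in \cite{do}, and
Gal deduced the case $d=4$. We assume no case of that inequality. Our concern is the
topological term. On the basis of computer experiments, Bibby et al.\ \cite{bi}
conjectured that $\gamma_2\geq16\beta_1$ for all flag 3-manifolds, and they showed that
this would be sharp. We prove their conjecture, together with its analogue in all
higher dimensions.

\begin{theo}[Lower Bound Theorem for Flag Manifolds]\label{main}
Let $M$ be a flag homology $d$-manifold, $d\geq3$. Then, for every field $\FF$,
\[
\gamma_2(M)\geq2(d^2-1)\,\beta_1(M;\FF).
\]
\end{theo}

The proof follows the plan of \cite[Lemma 4.2]{bd}, where the vertices are inserted
one by one and a new loop is detected in the link of the vertex which creates it.
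Bagchi and Datta later averaged this process over all orders \cite{bd2}, and the
average underlies Murai's proof. In our version all the vertices are inserted at once,
by letting their weight $t$ grow from $0$ to $1/2$.

A finitely generated graded $U(G)$-module is finitely generated over the central
polynomial ring $\FF[z_{vv'}]$. So its size is a polynomial in $q$ divided by
$(1+q)^{f_0}$, and is a smooth function of $t$ on $[0,1/2]$. Put
\[
\Phi(t)=b_0(M)-b_1(M)+b_2(M).
\]

\begin{lemma}\label{sweep}
$\Phi(0)=1$, and $\Phi'(t)\leq\sum_v\big(b_1(\lk v)-b_0(\lk v)\big)$.
\end{lemma}

\begin{proof}
Write $r_i(G)=\|\partial{\cal C}_i(G)\|$. Then
\[
\Phi=1-f_0t+f_1t^2-r_3(M),\qquad
b_1(\lk v)-b_0(\lk v)=t\deg v-1-r_2(\lk v).
\]
Since $0\leq r_3(M)\leq f_2t^3$, we have $\Phi(0)=1$. It remains to prove that
$dr_3(M)/dt\geq\sum_vr_2(\lk v)$.

All these modules are graded by $\ZZ^V$. Give each vertex its own variable $q_v$, put
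$t_v=q_v/(1+q_v)$, and define sizes by multigraded Hilbert series. They are again
smooth functions. By the chain rule, it suffices to show that
$\partial r_3(M)/\partial t_v\geq r_2(\lk v)$ for each $v$.

Project ${\cal C}(M)$ onto the summands whose faces contain $v$. Up to sign and a
shift of index, this is a chain map onto
${\cal C}(\lk v)\otimes_{U(\lk v)}y_vU(M)$. Here $y_vU(M)$ is a free left
$U(\lk v)$-module. So the image of $\partial{\cal C}_3(M)$ has size $t_vr_2(\lk v)$,
and
\[
r_3(M)=t_v\,r_2(\lk v)+\|Q\|,
\]
where $Q$ is a multigraded submodule of ${\cal C}_2(M-v)\otimes_{U(M-v)}U(M)$. Since
$r_2(\lk v)$ does not depend on $q_v$, we need only show that $\|Q\|$ is
non-decreasing in $q_v$.

Let $R=\FF[y_v,z_{va}:a\notin N[v]]/(y_v^2)$. The ambient module of $Q$ is a free
right $R$-module on a multihomogeneous $\FF$-basis $\{\xi\}$ of ${\cal C}_2(M-v)$.
With respect to a term order, the leading terms of $Q$ span a module
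$\bigoplus\xi I_\xi$, where the $I_\xi$ are monomial ideals of $R$. This module has the
same multigraded Hilbert series as $Q$. Since $h_{U(M)}=h_{U(M-v)}h_R$, we get
\[
\|Q\|=\sum_\xi\frac{\mathbf{q}^{\deg\xi}}{h_{U(M-v)}}\cdot\frac{h_{I_\xi}}{h_R}.
\]
The first factor does not involve $q_v$. The second is the probability that a monomial
of $R$, chosen with probability proportional to its weight, lies in $I_\xi$. The
exponents of this monomial are independent: that of $y_v$ is $1$ with probability
$t_v$, and that of $z_{va}$ is geometric with ratio $q_vq_a$. Each is stochastically
increasing in $q_v$. As $I_\xi$ is closed under raising exponents, the probability is
non-decreasing in $q_v$.
\end{proof}

\begin{lemma}\label{end}
If $d\geq3$, then $\Phi(1/2)\geq\beta_1(M;\FF)$.
\end{lemma}

\begin{proof}
Let $K$ be the fraction field of the central polynomial ring. Extend scalars to $K$
throughout, and write $U$ for the resulting algebra. At $t=1/2$, the size of a module is
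its dimension over $K$ divided by $\dim_KU=2^{f_0}$.

If an induced subgraph contains a non-edge $aa'$, then its ${\cal H}_0$ vanishes,
because $z_{aa'}$ is invertible and lies in $y_aU+y_{a'}U$. This applies to $M$, to its
vertex links and stars, and to $\st v\cap\st v'$ for every edge $vv'$. Theorem
\ref{sphere}, with $e=d\geq3$ and $\rho=0$, now gives ${\cal H}_1(\lk v)=0$. By
(\ref{join}), ${\cal H}_1(\st v)=0$.

For $x\in U$, let $\pi_v(x)\in{\cal C}_1(M)/\partial{\cal C}_2(M)$ be the class of any
chain in ${\cal C}_1(\st v)$ with boundary $x$. This is well defined and additive. For
adjacent $v,v'$, the chain can be chosen in $\st v\cap\st v'$. As $M$ is connected,
$\pi_v=\pi$ is independent of $v$. The class of a cycle $\sum v\otimes x_v$ is then
$\sum\pi(x_v)=\pi(0)=0$. Thus ${\cal H}_1(M)=0$.

It remains to show that the map ${\cal H}_2(M)\to H_1(M;\FF)\otimes U$, induced by
inclusion into the simplicial chain complex, is onto. Take $x\in U$ and a closed edge
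path with vertices $v_i$, $i\in\ZZ/k\ZZ$. Choose
$\alpha_i\in{\cal C}_1(\st v_i\cap\st v_{i+1})$ with $\partial\alpha_i=x$, and then
$\eta_i\in{\cal C}_2(\st v_i)$ with $\partial\eta_i=\alpha_i-\alpha_{i-1}$. The sum
$\eta=\sum\eta_i$ is a cycle of ${\cal C}_2(M)$.

In the cone $\st v_i\cap\st v_{i+1}$, choose an ordinary simplicial 1-chain $\tau_i$
with coefficients in $U$ such that $\partial\tau_i=\alpha_i-v_i\otimes x$. Then
\[
\eta_i-\tau_i+\tau_{i-1}-[v_{i-1},v_i]\otimes x
\]
is a simplicial cycle in the cone $\st v_i$, and hence a boundary. Summing over $i$ shows
that $\eta$ maps to the class of the path tensored with $x$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}.}
We have
\[
\int_0^{1/2}t(1-t)\rho^{d-2}\,dt=\frac1{4(d^2-1)},\qquad
\int_0^{1/2}\rho^{d}\,dt=\frac1{2(d+1)} .
\]
Apply Theorem \ref{sphere} with $e=d$ to each vertex link. Lemmas \ref{end} and
\ref{sweep} then give
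\[
\beta_1(M;\FF)\leq\Phi(1/2)\leq
1+\sum_v\Big(\frac{\deg v-2d}{4(d^2-1)}-\frac1{2(d+1)}\Big)
=\frac{\gamma_2(M)}{2(d^2-1)} .
\]
\hfill$\Box$

\begin{remark}
{\rm The hypothesis $d\geq3$ is needed. A triangulated torus has $\gamma_2=6$ and
$\beta_1=2$.}
\end{remark}

\section{Some examples}

The following is a flag version of K\"uhnel's construction \cite{ku}, as presented in
\cite[Section 3]{bd}. Throughout, $d\geq3$.

\medskip
\noindent{\bf The construction.} Let $J^d$ be the flag complex on $\ZZ\times\{\pm1\}$ in
which $(j,\varepsilon)$ and $(j',\varepsilon')$ are adjacent if $0<|j-j'|<d$, or if
$|j-j'|=d$ and $\varepsilon=\varepsilon'$. Every vertex has degree $4d-2$. A facet has
one vertex over each of $d+1$ consecutive integers, with equal signs at the two ends.

Let $e_j$, with $j$ taken modulo $d$, be a basis of $\RR^d$. Realize $O_d$ with vertices
$\pm e_j$. The map $(j,\varepsilon)\mapsto(j,\varepsilon e_j)$ extends linearly to a
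homeomorphism $|J^d|\to\RR\times|O_d|$. Indeed, the preimage of $\RR\times\{x\}$ is a
broken line. One traverses it by repeatedly shifting the barycentric weight of the lowest
vertex $(j,\varepsilon)$ to $(j+d,\varepsilon)$, and the first coordinate increases
strictly along it.

Take $m\geq3d$ and signs $\sigma_j=\pm1$ which depend only on $j$ modulo $d$. If $m=3d$,
take all $\sigma_j=-1$. The automorphism
$(j,\varepsilon)\mapsto(j+m,\sigma_j\varepsilon)$ and its non-zero powers move every
vertex through graph distance at least 4. This is clear except for a displacement of
exactly $3d$. In that case, a path of length 3 would consist of three steps of length $d$,
and so would preserve the sign. Hence cliques in the quotient lift, and the quotient
$J^d_{2m}(\sigma)$ is a flag complex on $2m$ vertices.

This complex triangulates the mapping torus of the orthogonal map
$e_j\mapsto\sigma_je_{j+m}$ on $S^{d-1}$. The bundle is the product if this map has
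determinant $1$, and is twisted otherwise. Both cases occur for each $m>3d$. For $m=3d$
the map is antipodal, and we denote the complex by $J^d_{6d}$. It triangulates
$S^1\times S^{d-1}$ for even $d$, and the twisted bundle for odd $d$.

\begin{theo}\label{sharp}
For all $d\geq3$ and $b\geq0$, there is a flag triangulated closed $d$-manifold with
$\beta_1=b$ over every field and $\gamma_2=2(d^2-1)b$.
\end{theo}

\begin{proof}
For $b=0$ take $O_{d+1}$. Each $J^d_{2m}(\sigma)$ has $\beta_1=1$ and $f_1=(2d-1)f_0$, so
it serves for $b=1$. The two edges joining $(0,\varepsilon)$ to $(d,\varepsilon)$ have link
$O_{d-1}$. Subdividing either of them preserves flagness and adds one vertex and $2d-1$
edges. Subdividing both leaves $\gamma_2$ unchanged and produces two non-adjacent vertices
with link $O_d$.

Given two flag manifolds, each having a vertex with link $O_d$, delete these vertices and
identify their links. The links are induced subcomplexes, so this connected sum is flag. It
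has $2d+2$ fewer vertices and $2d(d+1)$ fewer edges than the disjoint union. Since
$(2d-1)(2d+2)-2d(d+1)=2(d^2-1)$, the number $\gamma_2$ is additive, and so is $\beta_1$.
Join $b$ copies of the subdivided complex in a chain.
\end{proof}

\section{Uniqueness of $J^d_{6d}$}

In this section $M$ is a flag triangulation of a closed connected $d$-manifold, with
$d\geq3$ and $H_1(M;\ZZ)\neq0$. We use a theorem of Kozlov \cite{ko}: if the non-edges of a
flag complex form a spanning path or cycle, then the complex is contractible, or is homotopy
equivalent to a sphere or to a wedge of two spheres of the same dimension.

\begin{lemma}\label{anti}
Every vertex $v$ of $M$ has at least $2d+1$ non-neighbours. If it has exactly $2d+1$, then
they induce a copy of $O_d$ together with a vertex $v'$, whose neighbours in this copy are
precisely one antipodal pair.
\end{lemma}

\begin{proof}
Choose a field over which $M$ is orientable and $\beta_1\neq0$; if $M$ is non-orientable,
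take $\FF_2$. Put $G=M-N[v]$. By Lemma \ref{dual}$(b)$, we have
$H_i(G)\cong\wH_{d-i}(M)$. So $H_{d-1}(G)$ and $H_1(G)$ are both non-zero.

Suppose that $G$ has at most $2d+1$ vertices, and let $W$ be minimal with
$H_{d-1}(G[W])\neq0$. By Lemma \ref{match}, each vertex of $W$ has at least $2d-2$
neighbours and at least one non-neighbour in $W$. If $\#W=2d+1$, then $G=G[W]$ and its
non-edges form disjoint paths and cycles. By Kozlov's theorem and the formula for the
homology of a join, $G$ then has reduced homology in at most one degree. This is impossible,
since $d-1\neq1$.

Hence $\#W=2d$ and $G[W]=O_d$, which has no $H_1$. So $G$ has one more vertex $v'$, and the
link of $v'$ in $G$ is disconnected. The only disconnected induced subcomplexes of $O_d$ are
its antipodal pairs.
\end{proof}

\begin{theo}\label{unique}
$M$ has at least $6d$ vertices, and if it has exactly $6d$ then it is isomorphic to
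$J^d_{6d}$. Further, its number $n$ of vertices satisfies
\[
n(n-6d)\geq4(d^2-1)\big(\beta_1(M;\FF)-1\big)\quad\mbox{for every field }\FF .
\]
\end{theo}

\begin{proof}
Lemma \ref{anti} and Theorem \ref{main} give
\[
\tfrac12n(n-2d-2)\geq f_1\geq(2d-1)n+2(d^2-1)(\beta_1-1).
\]
This is the stated inequality. Since $\beta_1\geq1$ over some field, it gives $n\geq6d$.

Let $n=6d$. Then every vertex $v$ has exactly $2d+1$ non-neighbours. By Lemma \ref{anti},
they consist of $v'$, a non-edge $\{a,b\}$, and a set $R_v$ inducing $O_{d-1}$. The vertex
$v'$ is adjacent to $a$ and $b$, and to no vertex of $R_v$. Call $v'$ the {\em twin} of $v$,
and call $a,b$ its {\em partners}.

The number of common non-neighbours of $v$ and $y$ is $2d-2$ if $y=v'$, it is $2$ if
$y\in R_v$, and it is $1$ if $y$ is a partner of $v$. These numbers are distinct, so the
three relations are symmetric. In particular $v''=v$ and $R_{v'}=R_v$. For $y\in R_v$, the
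common non-neighbours of $v$ and $y$ are $v'$ and the antipode of $y$ in $R_v$. By symmetry
$y'$ is one of them, so $y'$ is that antipode. Thus $R_v$ is a union of twin pairs.

The non-edge $ab$ has the common non-neighbour $v$, which lies neither in $R_a$ nor in
$\{a',b'\}$. So $a$ and $b$ are partners. Consequently, any two of $v,a,b$ have only the
third as a common non-neighbour, and counting gives
\begin{equation}\label{part}
V(M)=\{v,a,b,v',a',b'\}\sqcup R_v\sqcup R_a\sqcup R_b .
\end{equation}
Hence $N(v)=\{a',b'\}\cup R_a\cup R_b$. If $a'$ and $b'$ were adjacent, then $va'b'$ would be
a maximal face, because $a'$ has no neighbour in $R_a$ and $b'$ has none in $R_b$. This is
impossible for $d\geq3$. By symmetry, $v',a',b'$ are mutually non-adjacent, and by
(\ref{part}) they are partners. So $v,a',b,v',a,b'$ is an induced hexagon whose opposite
vertices are twins.

The vertices are therefore partitioned into $d$ hexagons, each consisting of three twin
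pairs. Call two twin pairs $\{v,v'\}$ and $\{y,y'\}$ {\em remote} if $y\in R_v$. Pairs in
different hexagons are joined by no edge if they are remote, and by all four edges otherwise.
By (\ref{part}), remoteness is a perfect matching between the pairs of any two hexagons. No
three pairs are mutually remote, since $R_v$ induces $O_{d-1}$.

Label the pairs of one hexagon by $\ZZ/3\ZZ$, and transfer the labels to the other hexagons
through their matchings with it. The matching between two of the other hexagons has no fixed
label, so it is $x\mapsto x\pm1$. Direct it so that it is $x\mapsto x+1$. This defines a
tournament on $d-1$ hexagons. A directed triangle would yield three mutually remote pairs, so
the tournament is transitive.

Any labelled hexagons of the above kind are isomorphic by a label-preserving map. So the graph
of $M$, and hence $M$, is determined up to isomorphism. As $J^d_{6d}$ satisfies the
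hypotheses, $M\cong J^d_{6d}$.
\end{proof}

Theorem \ref{unique} and the examples of Section 5 give the following.

\begin{cor}
Let $d\geq3$. For even $d$ the product $S^1\times S^{d-1}$, and for odd $d$ the twisted
$S^{d-1}$-bundle over $S^1$, has a unique vertex-minimal flag triangulation, namely
$J^d_{6d}$.
\end{cor}

\begin{cor}
For $d\geq3$, a vertex-minimal flag triangulation of the other $S^{d-1}$-bundle over $S^1$ has
$6d+1$ or $6d+2$ vertices.
\end{cor}

These corollaries are the flag analogues of the results of \cite{bd} and \cite{css}, where the
corresponding numbers for arbitrary triangulations are $2d+3$ and $2d+4$. In dimension 2, the
minimum of $12=6d$ vertices for a flag torus was established in \cite{bi}. We have not decided
between the two values in the last corollary, nor have we classified the cases of equality in
Theorem \ref{main}.

{\small
\begin{thebibliography}{99}

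\bibitem{at} C. A. Athanasiadis, Some combinatorial properties of flag simplicial
pseudomanifolds and spheres, {\em Ark. Mat.} {\bf 49} (2011), 17--29.

\bibitem{bd} B. Bagchi and B. Datta, Minimal triangulations of sphere bundles over the circle,
{\em J. Combin. Theory Ser. A} {\bf 115} (2008), 737--752.

\bibitem{bd2} B. Bagchi and B. Datta, On stellated spheres and a tightness criterion for
combinatorial manifolds, {\em European J. Combin.} {\bf 36} (2014), 294--313.

\bibitem{bi} C. Bibby, A. Odesky, M. Wang, S. Wang, Z. Zhang and H. Zheng, Minimal flag
triangulations of lower-dimensional manifolds, arXiv:1909.03303.

\bibitem{css} J. Chestnut, J. Sapir and E. Swartz, Enumerative properties of triangulations of
spherical bundles over $S^1$, arXiv:math/0611039.

\bibitem{ddjo} M. W. Davis, J. Dymara, T. Januszkiewicz and B. Okun, Weighted $L^2$-cohomology
of Coxeter groups, {\em Geom. Topol.} {\bf 11} (2007), 47--138.

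\bibitem{do} M. W. Davis and B. Okun, Vanishing theorems and conjectures for the
$\ell^2$-homology of right-angled Coxeter groups, {\em Geom. Topol.} {\bf 5} (2001), 7--74.

\bibitem{ga} \'S. R. Gal, Real root conjecture fails for five- and higher-dimensional spheres,
{\em Discrete Comput. Geom.} {\bf 34} (2005), 269--284.

\bibitem{ka} G. Kalai, Rigidity and the lower bound theorem 1, {\em Invent. Math.} {\bf 88}
(1987), 125--151.

\bibitem{ko} D. N. Kozlov, Complexes of directed trees, {\em J. Combin. Theory Ser. A}
{\bf 88} (1999), 112--122.

\bibitem{ku} W. K\"uhnel, Higher dimensional analogues of Cs\'asz\'ar's torus, {\em Results
Math.} {\bf 9} (1986), 95--106.

\bibitem{ln} F. H. Lutz and E. Nevo, Stellar theory for flag complexes, {\em Math. Scand.}
{\bf 118} (2016), 70--82.

\bibitem{mu} J. R. Munkres, {\em Elements of Algebraic Topology}, Addison-Wesley, 1984.

\bibitem{mur} S. Murai, Tight combinatorial manifolds and graded Betti numbers, {\em Collect.
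Math.} {\bf 66} (2015), 367--386.

\bibitem{ns} I. Novik and E. Swartz, Socles of Buchsbaum modules, complexes and posets,
{\em Adv. Math.} {\bf 222} (2009), 2059--2084.

\bibitem{wh} W. Whiteley, Vertex splitting in isostatic frameworks, {\em Structural Topology}
{\bf 16} (1990), 23--30.

\end{thebibliography}
}

\end{document}
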